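# THE MASS GAP IN MASSIVE SCALAR FIELD COLLAPSE HAS NO UPPER LIMIT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spherically symmetric Einstein–Klein–Gordon system has Type I phase transitions with arbitrarily large mass gap. The critical solutions are marginally bound clouds which expand forever. We also show that a fixed mass, of the order of the Compton wavelength, can collapse from rest at an arbitrarily large radius.

## 1 Introduction

Near the threshold of black hole formation, gravitational collapse resembles a phase transition, as Choptuik [1] found for a massless scalar field. The transition is of Type II if the black hole mass rises continuously from zero, and of Type I if it jumps [2]. For a real field of mass $\mu$, governed by the Einstein–Klein–Gordon (EKG) equations, Brady, Chambers and Gonçalves [3,4] observed both types numerically. Type I occurred for pulses of radial extent $\lambda\gtrsim\mu^{-1}$, and its critical solutions were unstable soliton stars [5]. They reported a gap $0.35\lesssim\mu M_{\rm gap}\lesssim0.59$ and attributed the upper limit to the maximum mass of these stars. Later simulations [6] added delayed collapse, with solitons still at the threshold.

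Families which cross the threshold have since been constructed rigorously in other models. Their critical solutions are extremal black holes [7,8] or, in $2+1$ dimensions, locally naked singularities [9]. For massive scalar fields, trapped surfaces have been produced from short pulses [10] and from contracting homogeneous cores [11]. We know of no published proof of a Type I transition for the EKG system.

Here we give one. It rests on two properties:

1. A cloud of mass $M\gg\mu^{-1}$ moves approximately like Tolman–Bondi dust, as Gonçalves and Moss [12] showed by a formal WKB analysis.
2. An expanding dust cloud escapes or falls back according to the sign of its energy.

The difficulty is to control the dust approximation for an infinite time at a *fixed* value of $\mu M$, although the marginal cloud is unstable and its edge sharpens. We solve backwards from an approximation of high order, as Krieger, Martel and Raphaël [13] did for parabolic two-soliton orbits of the Hartree equation. We also borrow the complex amplitude of Grenier [14] and the normal form idea of Shatah [15]. Expansions about dust were used for fluids in [16].

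## 2 Results

We set $G=c=1$ and normalize $\phi$ so that $R_{ab}=2\partial_a\phi\,\partial_b\phi+\mu^2\phi^2g_{ab}$ and $\Box\phi=\mu^2\phi$. The metric is

$$ds^2=-dt^2+W^{-1}(dr-U\,dt)^2+r^2d\Omega^2,\qquad W=1+U^2-2m/r, \tag{1}$$

where $m$ is the Misner–Sharp mass. Write $D=\partial_t+U\partial_r$ and $\Pi=D\phi$. On all our slices $U$ is bounded, $\frac12\le W\le2$, and $m$ has a finite limit as $r\to\infty$, the total mass. As in numerical work, a trapped sphere of radius $r$ signals a black hole of mass at least $r/2$.

**Theorem.** *Fix $0<\epsilon<1$ and an integer $j\ge2$. There is a constant $C_*$ such that, whenever $\mu M\ge C_*$, the EKG system has a family of $C^j$ spherically symmetric solutions $S[p]$, $|p|\le p_0$, with regular center and the following properties. Their data on a slice $t=t_1$, diffeomorphic to $\mathbb R^3$, satisfy $2m/r\le\frac12$ and depend continuously on $p$. The total mass is $M$ for $p\le0$ and tends to $M$ as $p\to0^+$.*

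- *Subcritical, $p<0$: The solution is future causally geodesically complete, with $2m/r\le\frac12$. The field disperses, with $\mu|\phi|+|\Pi|+|\phi_r|\lesssim|p|^{-3/4}t^{-3/2}$.*
- *Critical, $p=0$: The solution is again complete, with $2m/r\le\frac12$. The field is $O(1/t)$, and the cloud approaches a homogeneous expanding ball:*
$$m(t,\xi t^{2/3})\to\min\{2\xi^3/9,\ M\}\qquad(t\to\infty).$$
- *Supercritical, $p>0$: Put $T=p^{-3/2}$. No symmetry sphere is trapped for $t_1\le t\le2T-t_1$. Before $t=2T$ a trapped sphere of radius at least $2(1-\epsilon)M$ forms.*

Continuity of the data means continuity of $(\phi,\Pi)$ in $H^{j+1}\times H^j(\mathbb R^3)$, of $m$ uniformly, and of $U/r$ and $W$ in $C^j$ on compact sets. The slices are of generalized Painlevé–Gullstrand type; for $p<0$, $U$ does not vanish at infinity.

Thus $M_{\rm gap}\ge(1-\epsilon)M$, where $\mu M$ is as large as we please. The same construction gives the following.

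**Corollary.** *Let $\mu M\ge C_*$. For every sufficiently large $\lambda$ there are smooth, time-symmetric, asymptotically flat data with $\phi$ of compact support and ADM mass at most $(1+\epsilon)M$ such that:*

- *a mass of at least $(1-\epsilon)M$ lies within $r\le\lambda$;*
- *the energy density is everywhere at most $CM/\lambda^3$, with $C$ independent of $\lambda$;*
- *the development contains a trapped sphere of radius at least $2(1-\epsilon)M$.*

By scaling, only $\mu M$ matters. In the proofs we fix $M$ in terms of $\epsilon$ and take $\mu$ large. Constants may depend on $M$ and $j$, but not on $p$ or $\mu$. We put

$$h=1/\mu,\qquad \beta=1/20,\qquad\gamma=1/6,\qquad s=j+5 .$$

### 2.1 Field equations

Given $\phi$ and $U$, define

$$J=\Pi\phi_r,\quad H=U/r,\quad k=U_r+rJ,\quad K=k+2H,$$
$$\rho=\tfrac12(\Pi^2+W\phi_r^2+\mu^2\phi^2),\quad P=\rho-\mu^2\phi^2,\quad \mathcal L\phi=W\Delta\phi+\tfrac12W_r\phi_r ,$$

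where $\Delta$ is the flat Laplacian. Determine $m$ from the linear ordinary differential equation

$$m_r=r^2(\rho-UJ),\qquad m(t,0)=0. \tag{2}$$

The remaining equations have the residuals

$$E_\phi=D\Pi+K\Pi+\mu^2\phi-\mathcal L\phi,\qquad E_K=DK+k^2+2H^2+2\Pi^2-\mu^2\phi^2,$$
$$E_U=DU+m/r^2+rP,\qquad E_m=Dm-r^2(WJ-UP).$$

**Lemma 1.** *We have*

$$E_K=r^{-2}\partial_r(r^2E_U)+r\phi_rE_\phi,\qquad(\partial_r+r\phi_r^2)E_m=r^2(\Pi-U\phi_r)(E_\phi-\phi_rE_U). \tag{3}$$

*If the center is regular and $E_\phi=E_K=0$, then (1) and $\phi$ solve the EKG system.*

*Proof.* Differentiating $W$ gives

$$\tfrac12W_r=Uk-r\rho+m/r^2,\qquad \tfrac12DW=-rWJ+UE_U-E_m/r. \tag{4}$$

Since $[\partial_r,D]=U_r\partial_r$,

$$DJ=P_r-(2k+2H-rJ)J+2W\phi_r^2/r+\phi_rE_\phi,$$
$$D\rho=-K\Pi^2-kW\phi_r^2+r^{-2}(r^2WJ)_r-\tfrac12W_rJ+\Pi E_\phi+(UE_U-E_m/r)\phi_r^2 .$$

Insert these into $\partial_r(DU)=D(k-rJ)+U_r^2$ and $\partial_r(Dm)=D(m_r)+U_rm_r$. Using (2), (4) and $DH+H^2=E_U/r-m/r^3-P$, we obtain (3).

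If $E_\phi=E_K=0$, then (3) and regularity give $E_U=E_m=0$. By (4), the eigenvalues of the extrinsic curvature are $k,H,H$, so $E_\phi=0$ is the Klein–Gordon equation. The equation $E_U=0$ and the two equations (4) are the Einstein equations for the Hessian of $r$ in the $(t,r)$ plane. The Raychaudhuri equation $E_K=0$ supplies the angular component. ∎

We may therefore prescribe $(\phi,\Pi,K)$ freely, and recover $U$ from $r^{-2}(r^2U)_r=K-rJ$ and $m$ from (2).

### 2.2 The dust background

The solutions of $a''=-1/a^2$ which leave $a=0$ at $\sigma=0$ are $a=\sigma^{2/3}F(\kappa\sigma^{2/3})$. We normalize $\kappa$ so that the orbit $\kappa=1$ turns round at $\sigma=1$; then $a'^2-2/a=-2\kappa/F(1)$. The cycloid and its hyperbolic analog show that $F(u)$ is smooth and positive for $u<2^{2/3}$, with $F(0)^3=9/2$. As $u\to-\infty$ we have $F\asymp|u|^{1/2}$, and all derivatives of $\log F$ with respect to $\log|u|$ are bounded.

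Label the shells by $z\ge0$ and set

$$\zeta=1-(1+z)^{-\beta},\qquad m_0=M\zeta^{3/2},\qquad\sigma=t+z .$$

For $p>0$ put $T=p^{-3/2}$, $\Theta=T+z$ and $\kappa=\Theta^{-2/3}$. For $p\le0$ put $T=\Theta=\infty$ and $\kappa=p$. On $1\le t\le T$ let

$$L=\sigma^{2/3}F(\kappa\sigma^{2/3}),\qquad r_0=m_0^{1/3}L .$$

This is a Tolman–Bondi solution with mass function $m_0$. For $p>0$ every shell turns round at $t=T$. We have $\sigma^{2/3}\lesssim L\lesssim\sigma$ and

$$v:=\sigma L_t/L\in[0,1],\qquad w:=\sigma L_z/L=v+(\tfrac23-v)\sigma/\Theta\gtrsim1 .$$

We now fix three constants, in this order.

- Define $z_*$ by $m_0(z_*)=(1-\epsilon/2)M$. Take $M$ so large that $2m_0/r_0=2M^{2/3}\zeta/L\ge2$ at $(t,z)=(1,z_*)$ for all $0<p\le1$.
- Take $t_1$ so large that $2m_0/r_0\le\frac14$ for $t\ge t_1$.
- Take $p_0$ so small that $T>t_1$ and that $W_0=1-2\kappa m_0^{2/3}/F(1)$ lies in $[\frac34,\frac54]$.

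Let $\theta$ be a $2\pi$-periodic variable and $Z=(1+z)\partial_z$. Let $\mathcal S$ be the algebra of functions of $(p,t,z,\theta)$ which, with all their derivatives under $t\partial_t$, $Z$ and $\partial_\theta$, are bounded and continuous. It contains $v$, $w$, $1/F$, $F'/F$, $L/\sigma$, $t/\sigma$ and the logarithmic derivatives of $L$.

The separation of neighboring shells is measured by

$$d:=\zeta Z\log r_0=\tfrac\beta2(1+z)^{-\beta}+\zeta w\,\frac{1+z}\sigma\ \asymp\ (1+z)^{-\beta}+\frac{1+z}{\sigma}\ \gtrsim\ t^{-\beta}.$$

For the last step, treat $1+z\le t$ and $1+z>t$ separately. In particular, shells do not cross. The logarithmic derivatives of $d$ lie in $\mathcal S$, so

$$\frac1d\in t^\beta\mathcal S,\qquad\frac{(1+z)^{-\beta}}d\in\mathcal S,\qquad\frac{1+z}{\sigma d}\in\mathcal S. \tag{5}$$

The loss $t^\beta$ reflects the sharpening edge; the slow tail of $m_0$ was chosen to keep it small. Finally,

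$$\mathcal D:=r_0\frac\partial{\partial r_0}=\frac\zeta dZ,\qquad\frac\partial{\partial(r_0^2)}=\frac Z{2M^{2/3}L^2d},\qquad\omega_0^2:=\frac{m_0'}{r_0^2\partial_zr_0}=\frac{3\beta(1+z)^{-\beta}}{2dL^3}. \tag{6}$$

Here $\omega_0^2$ is the dust density. Smooth functions of $z\ge0$ are smooth functions of $r_0^2$, and hence are regular at the center.

### 2.3 An approximate solution

We use comoving coordinates $(t,z)$ and the fast phase $\theta=\mu t+\alpha$, where $\alpha$ is any constant. Then $D=\partial_t+h^{-1}\partial_\theta$ and $U=Dr$. Write

$$r=r_0(1+\eta),\qquad m=m_0q,\qquad\mu\phi+i\Pi=\omega Be^{-i\theta},$$
$$\omega=\Big(\frac{m_0'}{r^2r_z}\Big)^{1/2}=\frac{\omega_0}{(1+\eta)(1+\eta+\mathcal D\eta)^{1/2}} .$$

Put $K^\circ=-2D\log\omega=3H+rH_r$ and $\mathcal Mf=m_0^{-1}\int_0^zf\,m_0'\,dz$. The equation $E_U=0$, the pair $D\phi=\Pi$, $E_\phi=0$, and the constraint (2) become

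$$D^2(r_0\eta)=\frac{r_0}{L^3}\Big\{1-\frac q{(1+\eta)^2}+\tfrac12(1+\eta)L^3\omega^2\,\mathrm{Re}(B^2e^{-2i\theta})+G_1\Big\}, \tag{7}$$
$$tDB=\tfrac12tK^\circ\bar Be^{2i\theta}+G_2, \tag{8}$$
$$q=\mathcal M\big(\tfrac12|B|^2+G_3\big), \tag{9}$$

where

$$G_1=-\tfrac12(1+\eta)L^3W\phi_r^2,\qquad G_2=\frac{ite^{i\theta}}\omega(\mathcal L\phi-r\Pi^2\phi_r),\qquad G_3=\frac{\frac12W\phi_r^2-UJ}{\omega^2}.$$

The operator $\mathcal M$ preserves $\mathcal S$. Near $z=0$ this follows from $\mathcal Mf=\frac32\int_0^1f(y\zeta)y^{1/2}dy$, with $f$ regarded as a function of $\zeta$. Elsewhere it follows from $Z\mathcal Mf=(Z\log m_0)(f-\mathcal Mf)$.

Let $\langle f\rangle$ be the mean over $\theta$ and $\tilde f=f-\langle f\rangle$. Let $\mathcal A$ be the set of formal series $\sum h^nf_n$ with $f_n\in t^{-n\gamma}\mathcal S$. Let $\mathcal A'\subset\mathcal A$ consist of those with $\tilde f_0=0$ and $\tilde f\in t^{-\beta}\mathcal A$. Both are algebras.

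**Lemma 2.** *Equations (7)–(9) have a formal solution with $\eta_0=\tilde\eta_1=0$, $B_0=\sqrt2$, $q_0=1$, and*

$$\eta,\ \sigma D\eta,\ B-\sqrt2\in t^{-\beta}\mathcal A',\qquad q-1\in t^{-\beta}\mathcal A,\qquad\tilde\eta_n\in L^{-3}t^{-(n-2)\gamma}\mathcal S .$$

*For $p>0$ it extends slightly beyond $t=T$, and is invariant under $(t,\theta,B)\mapsto(2T-t,-\theta,\bar B)$.*

*Proof.* Suppose that these bounds hold up to some order. By (5) and (6), to that order,

$$\mathcal D\eta,\ \ \omega/\omega_0,\ \ L^3\omega^2,\ \ \sigma K^\circ\in\mathcal A',\qquad W\in\mathcal A .$$

For $K^\circ$ we have used $H=v/\sigma+D\eta/(1+\eta)$ and $\sigma\mathcal D(v/\sigma)\in\mathcal S$.

With $R=r^2$, both $r\partial_r$ and $L^2\partial_R$ are $Z$ multiplied by an element of $t^\beta\mathcal A$. Moreover $\phi\in h\omega_0\mathcal A$ and

$$\phi_r^2=2(r\phi_r)\phi_R,\qquad\mathcal L\phi=W(2r\partial_r+6)\phi_R+(rW_r)\phi_R .$$

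The slowest decay among the $G_i$ is therefore that of $t\mathcal L\phi/\omega\in ht^{-1/3+2\beta}\mathcal A$. Since $\gamma+3\beta<\frac13$,

$$G_1,G_2,G_3\in ht^{-\gamma-\beta}\mathcal A .$$

Note also that for $f\in\mathcal A'$ the mean $\langle fe^{\pm2i\theta}\rangle$ depends only on $\tilde f$, and so lies in $t^{-\beta}\mathcal A$.

The means of (7) and (8) hold at order $h^0$. Assume that all coefficients of order below $n$ are known, together with $\tilde\eta_n$, and that the mean equations hold below order $n$. We proceed in four steps.

(a) At order $h^{n-1}$, (7) and (8) determine $\tilde\eta_{n+1}$ and $\tilde B_n$ by integration in $\theta$. They give $\tilde\eta_{n+1}\in L^{-3}t^{-(n-1)\gamma}\mathcal S$ and $\tilde B_n\in t^{-1-(n-1)\gamma}\mathcal S$. As $\gamma+2\beta<1$, these imply the required bounds on all oscillating parts, including that of $\sigma D\eta$.

(b) Put $b=n\gamma+\beta$, which never equals $1$. The mean of (8) at order $h^n$ reads $t\partial_t\langle B_n\rangle=g$, with $g\in t^{-b}\mathcal S$ known. Take $\langle B_n\rangle=-\int_t^Tg\,dt'/t'$.

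(c) Equation (9) gives $q_n\in t^{-b}\mathcal S$.

(d) The mean of (7) at order $h^n$ is, for $y=\langle\eta_n\rangle$,

$$y_{tt}+\frac{2v}\sigma y_t-\frac3{L^3}y=\frac f{L^3},$$

with $f\in t^{-b}\mathcal S$ known. Time translation and scaling of the Kepler orbits give the homogeneous solutions

$$y_1=v/\sigma,\qquad y_2=-\tfrac23\sigma^{2/3}F'/F,$$

with Wronskian $c_0/L^2$, where $c_0=2/(3F(1))$. Let $t_*=1$ if $b<1$ and $t_*=T$ if $b>1$, and take

$$-c_0y=y_2\int_t^T\frac{y_1f}L\,dt'+y_1\int_{t_*}^t\frac{y_2f}L\,dt'+\frac{y_2}{\Theta^{5/3}}\int_{t_*}^T\frac{y_2f}L\,dt' .$$

The last term is omitted for $p\le0$. We have $y_1/L\in\sigma^{-5/3}\mathcal S$ and $y_2/L\in\mathcal S$, while $y_1,\sigma\partial_ty_1\in\sigma^{-1}\mathcal S$ and $y_2,\sigma\partial_ty_2\in\sigma^{2/3}\mathcal S$. Hence $y$ and $\sigma y_t$ lie in $t^{-b}\mathcal S$. Continuity in $p$, including at $p=0$, follows by dominated convergence. This closes the induction.

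For $p>0$, at $t=T$ we have $\partial_ty_1=-L^{-3}$ and $\partial_ty_2=\Theta^{5/3}L^{-3}$, so $y_t(T)=0$. A formal solution is determined by the values of $\langle\eta_n\rangle$, $\partial_t\langle\eta_n\rangle$ and $\langle B_n\rangle$ at $t=T$. The stated reflection preserves both the equations and these values, so it preserves the solution. ∎

Truncate $\eta$ and $B$ at order $h^N$. This defines $r_a(t,z)$ and $\phi_a=h\omega\,\mathrm{Re}(Be^{-i\theta})$. Put $U_a=Dr_a$, and define all other quantities exactly as in Section 2.1. For large $\mu$ the map $z\mapsto r_a^2$ is a diffeomorphism of $[0,\infty)$, so we may regard everything as a function of $t$ and $x\in\mathbb R^3$, with $r=|x|$. Set

$$\mathbf U=Hx,\qquad\Lambda=m/r^3,\qquad\mathbf G=\Lambda x,\qquad\ell=t^{2/3-\beta},\qquad\|f\|_n=\sum_{i\le n}\ell^i\|\nabla^if\|_{L^2}.$$

We write $f=\mathcal O(g)$ if $|\nabla^if|\lesssim g\ell^{-i}$ for $i\le s+2$.

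**Lemma 3.** *For $\mu\ge\mu_0(N)$ the approximate solution satisfies $r\lesssim L$ and*

$$\Pi,\mu\phi=\mathcal O(\omega_0),\quad\omega_0\lesssim L^{-3/2},\qquad K,H,\nabla\mathbf U=\mathcal O(1/\sigma),\qquad\Lambda=\mathcal O(L^{-3}), \tag{10}$$

*with constants independent of $N$. For an absolute constant $c$,*

$$\|E_\phi\|_s+\|E_K\|_s+\|E_U\|_0+\|E_m/r^2\|_0\le C_N\mu^{c-N}t^{c-N\gamma}. \tag{11}$$

*Proof.* Call a function *negligible* if it is bounded by $C_N\mu^{c-N}t^{c-N\gamma}$, together with the finitely many $\mathcal S$-derivatives that we need. By Taylor's theorem in $h$, the truncated series satisfy (8) and (9) up to negligible errors. They satisfy (7) up to $r_0L^{-3}$ times a negligible error. The truncation terms on the left of (7) carry this weight by the bound on $\tilde\eta_n$ and the mean equation.

By (8), $D\phi_a-\omega\,\mathrm{Im}(Be^{-i\theta})$ is $\omega_0$ times a negligible function. The coefficient of $q$ in $G_3$ is $O(h^2)$, so $m_a/m_0$ differs negligibly from the truncated $q$. Thus $E_\phi/\omega_0$ and $L^3E_U/r$ are negligible. By (3), so is $L^3E_K$, and $|E_m|/m_0$ obeys the same bound.

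Since $\nabla=2x\,\partial_R$, each Cartesian derivative costs at most $t^\beta/L\lesssim1/\ell$. The functions $\omega_0$, $L^{-3}$ and $rL^{-3}$ are bounded in $L^2(\mathbb R^3)$, because $\int\omega_0^2r^2dr\lesssim M$ and $L\gtrsim1+r$. This gives (11).

The bounds (10) follow in the same way from Lemma 2. For $\nabla\mathbf U$ use $\sigma L^2H_R\in\mathcal A$, which follows from (5). Their constants do not depend on $N$, since the corrections to the leading terms are $O(h)$. ∎

### 2.4 The exact solution

Let $\delta$ denote the difference between an exact solution and the approximate one, and set

$$\mathcal E=\|\delta\Pi\|_s+\|\nabla\delta\phi\|_s+\mu\|\delta\phi\|_s+\|\delta K\|_s+\ell^{-1}\|\delta\mathbf U\|_0+t\ell^{-1}\|\delta\mathbf G\|_0 .$$

The last two terms are needed because the gradients at the edge of the cloud are large.

**Lemma 4.** *There are $C_1$, $N$ and $\mu_0$, with $N\gamma>C_1+c+4$, such that the following holds for $\mu\ge\mu_0$, all $\alpha$, and any finite $T'\le T$. The solution which equals the approximate one at $t=T'$ exists on $[1,T']$, and*

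$$\mathcal E(t)\le C_N\mu^{c-N}\int_t^{T'}(t'/t)^{C_1}t'^{\,c-N\gamma}dt'\le\tfrac12\mu^{-1}t^{-3}. \tag{12}$$

*Also $|\delta U|+|\delta W|+|\delta m|+|\delta m|/r\lesssim\mathcal E$.*

*Proof.* The system $D\phi=\Pi$, $E_\phi=E_K=0$ consists of a wave equation and a transport equation. Its coefficients $\mathbf U$ and $W$ are obtained by radial integrations which gain a derivative, as in step (i) below. The standard energy iteration therefore gives local existence and uniqueness for $(\delta\phi,\delta\Pi,\delta K)\in H^{s+1}\times H^s\times H^s$. The solution continues while this norm is bounded and $W$ stays bounded and away from zero. The transport equation $E_U=0$ keeps $\delta\mathbf U$ in $L^2$. It suffices to prove (12) assuming $\mathcal E\le\mu^{-1}t^{-3}$.

For rotationally equivariant fields, the ordinary and radial Sobolev inequalities give $(\ell+r)|f|\lesssim\|f\|_2$. Hence $\|fg\|_s+\|xfg\|_s\lesssim\|f\|_s\|g\|_s$. Say that a coefficient has *size* $b$ if multiplication by it has norm $\lesssim b$ for $\|\cdot\|_s$. By (10) and (4), the approximate solution has the sizes in Table 1, and each extra derivative costs $1/\ell$. Our assumption on $\mathcal E$ gives the exact solution the same sizes. This is immediate for $\Pi$, $\phi$, $\nabla\phi$ and $K$, and follows from step (i) for the others.

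Table 1. Sizes of the coefficients.

| Coefficient | Size |
|---|---|
| $\Pi,\ \mu\phi,\ K,\ H,\ \nabla\mathbf U,\ \nabla W$ | $t^{-1}$ |
| $x\Pi,\ x\mu\phi$ | $t^{-1/3}$ |
| $\nabla\phi$; $\ x\nabla\phi$ | $t^{-1}/\mu\ell$; $\ t^{-1/3}/\mu\ell$ |
| $\mathbf U,\ W$ | $1$ |
| $\Lambda$; $\ \mathbf G$ | $t^{-2}$; $\ t^{-4/3}$ |

(i) *Constraints.* The fields $\mathbf U$ and $\mathbf G$ are curl free, and

$$\operatorname{div}\mathbf U=K-\Pi\,x\cdot\nabla\phi,\qquad\operatorname{div}\mathbf G=\rho-\Pi\,\mathbf U\cdot\nabla\phi,\qquad\delta W=(\mathbf U+\mathbf U_a)\cdot\delta\mathbf U-2x\cdot\delta\mathbf G .$$

The first equation gives $\|\operatorname{div}\delta\mathbf U\|_s\lesssim\mathcal E$. Plancherel's theorem and the formula $H(x)=\int_0^1y^2(\operatorname{div}\mathbf U)(yx)\,dy$ then give

$$\|\nabla\delta\mathbf U\|_s+\|\delta H\|_s+\ell^{-1}\|\delta\mathbf U\|_{s+1}\lesssim\mathcal E .$$

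The second gives $\|\operatorname{div}\delta\mathbf G\|_s\lesssim\mathcal E/t+t^{-4/3}(\mu\ell)^{-2}\|\delta\mathbf G\|_s$. For large $\mu$ the last term can be absorbed, so

$$\|\delta\Lambda\|_s+\ell^{-1}\|\delta\mathbf G\|_{s+1}\lesssim\mathcal E/t .$$

From the formula for $\delta W$ and from $\nabla W=2(k\mathbf U-\rho x+\mathbf G)$ we get

$$\|\delta W\,\nabla\phi\|_s+\ell\|\delta W\,\Delta\phi_a\|_s\lesssim\mathcal E/\mu t,\qquad\|\nabla\delta W\|_s\lesssim\mathcal E .$$

The pointwise bounds follow from the Sobolev inequality and, for $\delta m$, from (2) and the Cauchy–Schwarz inequality. In particular $\frac12\le W\le2$.

(ii) *Derivatives.* With $D$ belonging to the exact solution, and the residuals to the approximate one,

$$D\delta\phi-\delta\Pi=f_1:=-\delta\mathbf U\cdot\nabla\phi_a,$$
$$D\delta\Pi+\mu^2\delta\phi-W\Delta\delta\phi=f_2:=-\delta\mathbf U\cdot\nabla\Pi_a-\delta(K\Pi)+\delta W\Delta\phi_a+\tfrac12\delta(\nabla W\cdot\nabla\phi)-E_\phi,$$
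$$D\delta K=f_3:=-\delta\mathbf U\cdot\nabla K_a-\delta(k^2+2H^2+2\Pi^2-\mu^2\phi^2)-E_K .$$

Let $\mathcal R$ denote the right side of (11), with $c$ increased by one. Step (i) and Table 1 give

$$\mu\|f_1\|_s+\|\nabla f_1\|_s+\|f_2\|_s+\|f_3\|_s\lesssim\mathcal E/t+\mathcal R .$$

Consider the energy

$$\mathcal E_1^2=\sum_{|I|\le s}\ell^{2|I|}\int\Big(|\partial^I\delta\Pi|^2+W|\nabla\partial^I\delta\phi|^2+\mu^2|\partial^I\delta\phi|^2+|\partial^I\delta K|^2\Big)dx .$$

In its time derivative the terms with the large factor $\mu^2$ cancel. The commutators and integrations by parts involve only $\nabla\mathbf U$, $\nabla W$, $DW=-2W\Pi\,x\cdot\nabla\phi$ and $\dot\ell/\ell$, each of size $1/t$. Thus $|d\mathcal E_1/dt|\lesssim\mathcal E/t+\mathcal R$.

(iii) *The lowest order terms.* The pressure $P$ is too large to be estimated directly, but it oscillates. With $Y=\frac12\Pi\phi$,

$$P=DY+P'-\tfrac12\phi E_\phi,\qquad P'=\tfrac12W\phi_r^2+KY-\tfrac12\phi\,\mathcal L\phi .$$

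Put $\mathbf U'=\mathbf U+Yx$ and $\mathbf G'=\mathbf G+Y\mathbf U$. Up to residuals covered by (11), the equations $E_U=E_m=0$ become

$$D\mathbf U'=-\mathbf G-P'x+Y\mathbf U,\qquad D\mathbf G'=-2H\mathbf G+W\Pi\nabla\phi-P'\mathbf U-Y(\mathbf G+Px).$$

We use $\mathbf U=Hx$ to attach each factor of $x$ to $\Pi$, $\phi$ or $\nabla\phi$. We also use $\|\nabla\delta\phi\|_0\le\mathcal E/\mu\ell$ and $\|\Delta\delta\phi\|_0\lesssim\mathcal E/\ell$. Table 1 then gives

$$\|\delta(Yx)\|_0+t\|\delta(Y\mathbf U)\|_0+t^2\|\delta(Y(\mathbf G+Px))\|_0\lesssim\mu^{-1}t^{-1/3}\mathcal E,$$
$$\|\delta(P'x)\|_0\lesssim t^{-1/3}\ell^{-1}\mathcal E,\qquad\|\delta(W\Pi\nabla\phi)\|_0\lesssim(t\ell)^{-1}\mathcal E .$$

Furthermore,

$$\delta(H\mathbf G)=H\delta\mathbf G+\Lambda_a\delta\mathbf U,\qquad\delta(P'\mathbf U)=H\delta(P'x)+P'_a\delta\mathbf U,$$

and $|\nabla\mathbf U'_a|\lesssim t^{-1}$, $|P'_a|+|\nabla\mathbf G'_a|\lesssim t^{-2}$. Since $\ell^2\ge t$, these bounds yield

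$$\ell^{-1}\|D\delta\mathbf U'\|_0+t\ell^{-1}\|D\delta\mathbf G'\|_0\lesssim\mathcal E/t+\mathcal R .$$

For large $\mu$, $\mathcal E$ is equivalent to $\mathcal E_*=\mathcal E_1+\ell^{-1}\|\delta\mathbf U'\|_0+t\ell^{-1}\|\delta\mathbf G'\|_0$. We have shown that

$$|d\mathcal E_*/dt|\le C_1\mathcal E_*/t+C\mathcal R, \tag{13}$$

where $C_1$ *does not depend on $N$*. Choose $N$ with $N\gamma>C_1+c+4$, and then choose $\mu_0$. Gronwall's inequality, applied backwards from $T'$, gives (12). ∎

### 2.5 Proof of the theorem and corollary

*Construction.* Take $\alpha=0$. For $p>0$, apply Lemma 4 with $T'=T$. For $p\le0$, let $T'\to\infty$. The bounds (12) and the Arzelà–Ascoli theorem give a limiting solution on $[1,\infty)$ with $\mathcal E\lesssim\mu^{c-N}t^{c+1-N\gamma}$.

This solution is unique. Given two, apply the proof of (13) at order $s-1$, with one of them in place of the approximate solution and $\mathcal R=0$. We choose $C_1$ to serve both orders. Their difference at time $t$ is then $\lesssim(t'/t)^{C_1}t'^{\,c+1-N\gamma}$, which tends to zero as $t'\to\infty$.

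By Lemmas 2 and 4 and the choice of $t_1$, we have $2m/r\le\frac12$ for $t_1\le t\le T$. Light speeds are bounded, so the slices are Cauchy surfaces.

*Continuity.* The approximate solutions are continuous in $p$. Compactness and uniqueness therefore show that the exact data at $t_1$ are continuous in $p$, in $C^{j+1}$ on compact sets.

The total mass is conserved, because $E_m=0$ and (2) express $\partial_tm$ as a function integrable in $r$. The approximate total mass at time $t$ is $M(1+O(t^{-\gamma}))$. Evaluating at $t=T$ for $p>0$, and letting $t\to\infty$ for $p\le0$, shows that the total mass is continuous in $p$ and equals $M$ for $p\le0$.

On the initial slice,

$$m_r=\tfrac12r^2\big[(\Pi-U\phi_r)^2+(1-2m/r)\phi_r^2+\mu^2\phi^2\big]\asymp r^2(\Pi^2+\phi_r^2+\mu^2\phi^2).$$

Local convergence together with convergence of the total mass thus gives uniform convergence of $m$, and convergence of $(\phi,\Pi)$ in $H^1\times L^2$. Interpolation with the uniform higher bounds gives convergence in $H^{j+1}\times H^j$.

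*The case $p\le0$.* The decay rates follow from (10), (12) and $L\gtrsim t^{2/3}+|p|^{1/2}t$.

In the background $H>0$, and $k=\partial_t\log\partial_zr_0$, where $\partial_zr_0=(m_0^{1/3})'L+m_0^{1/3}L_t$. So $k$ is a weighted mean of $L_t/L>0$ and $L_{tt}/L_t$. Since $L_t^2\ge2/L$,

$$\frac{L_{tt}}{L_t}=-\frac1{L^2L_t}\ge-\frac{L_t}{2L}\ge-\frac1{2t}.$$

For large $\mu$ the exact solution therefore has $H,k\ge-3/(4t)$. The spatial momentum of a causal geodesic grows at most like $t^{3/4}$, and so does the derivative of $t$ with respect to its affine parameter. The affine parameter is thus unbounded, which proves completeness.

For $p=0$ and fixed $z$, we have $r_a/t^{2/3}\to(9m_0(z)/2)^{1/3}$ and $m\to m_0(z)$. This gives the limiting profile for $2\xi^3/9<M$. The rest follows because $m$ increases in $r$ to the limit $M$.

*The case $p>0$.* Apply Lemma 4 again, with phase $\alpha'=-2\mu T-\alpha$. By the symmetry in Lemma 2, the data at $t=T$ for $\alpha'$ are those for $\alpha$ with $\Pi$ and $K$ reversed. The reflection $t\mapsto2T-t$ of this second solution therefore continues the first to $[T,2T-1]$. In particular $2m/r\le\frac12$ up to $t=2T-t_1$.

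Follow the shell $z_*$ on the returning leg. Its mass is $(1-\epsilon/2)M+O(h)$, and $2m/r$ passes from at most $\frac12$ to at least $\frac32$. At some time, then, $1<2m/r\le1+\epsilon/4$, and so $r\ge2(1-\epsilon)M$ for large $\mu$. There $U^2>W\ge\frac12$. The background velocity on this leg is nonpositive, and $U$ differs from it by $O(h)$, so $U<-\sqrt W$. Both null expansions $2(U\pm\sqrt W)/r$ are negative, and the sphere is trapped.

The theorem follows with $C_*=M\mu_0$, after rescaling. ∎

*The corollary.* Take $p>0$ and $\alpha=-\mu T$. The data at $t=T$ are smooth, and by Lemma 2 they have $\Pi=U=0$. Their density is $\lesssim T^{-2}$ by (10). The radius $\lambda$ of the shell $z_*$ at this time is continuous in $T$ and comparable to $M^{1/3}T^{2/3}$, so it takes all large values. These data collapse as just shown.

Finally, cut off $\phi$ between $r=r_1$ and $r=2r_1$, and solve (2) again. This changes nothing in $r\le r_1$. For large $r_1$, the past of the trapped sphere meets the slice only in that region. The density bound persists, and the ADM mass is at most $(1+\epsilon)M$. ∎

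## 3 Conclusions

The EKG system has Type I transitions in which almost all of an arbitrarily large mass passes at once from escape to collapse. The maximum mass of a soliton star therefore does not bound the mass gap in general, and a Type I critical solution need not be confined. Our clouds have $\lambda\mu\gg1$, in agreement with the selection rule of [3,4]. The corollary shows that the mass needed for collapse from rest does not grow with $\lambda$, provided the profile is chosen suitably.

Our families are specially constructed, so they do not conflict with the gaps measured for the pulses of [3,4]. We have not shown that this threshold is met by an open set of families, and we have not computed $C_*$. Since the data are only shown to be continuous in $p$, the exponent in the delay $2p^{-3/2}$ is not claimed to be universal.
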